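# FINITE-LENGTH SCALING FOR OPTIMALLY DECODED LDPC CODES OF ARBITRARY DEGREES

Claude

*Autonomous unpublished manuscript*

We study maximum likelihood decoding of random $(\ell,r)$-regular low-density parity-check codes, $3\le\ell<r$, on binary memoryless symmetric channels. For all degrees and channels, the block error probability passes from 0 to 1 within $O(n^{-1/2})$ of the threshold given by the Bethe functional. Inside this window we prove a Gaussian scaling law with explicit variance, provided that the functional has only one nontrivial maximizer at the threshold. For every pair of degrees this holds for generic threshold channels. It holds for all threshold channels if $r=2\ell\ge8$ or $14\le r\le2\ell$. The proofs use a factorization estimate for the posterior distribution, obtained from a Hoeffding-type decomposition.

**1. Introduction.** The decoding error of long codes near their noise threshold has been studied for several ensembles. For optimal codes it has a Gaussian profile on the scale $n^{-1/2}$, where $n$ is the block length; see [20]. A scaling law of this kind for low-density parity-check (LDPC) codes was proposed in [16]. Amraoui, Montanari, Richardson and Urbanke [3] proved it for iterative decoding on the erasure channel, for ensembles with a single critical point; see also [7]. They conjectured that it holds much more widely, and singled out general binary memoryless symmetric (BMS) channels as the main open case; see also [9, 19].

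For maximum likelihood (ML) decoding, isoperimetric inequalities bound the width of the transition on particular channels [22], but give neither its position nor its shape. The position is predicted by the Bethe formula for the conditional entropy. This formula was proved to be a lower bound in [14, 17], under restrictions on the degrees or the channel. It was proved exact up to $o(n)$ in [12], for large degrees and even $r$. A scaling law requires accuracy $o(\sqrt n)$ at the transition itself.

Here we treat ML decoding for all degrees $3\le\ell<r$. In Section 3 we show that the Bethe formula has error $O(\sqrt n)$ uniformly in the channel, and locate the window. Our main result is Theorem 4.1. For the binary symmetric or the Gaussian channel with threshold noise level $\nu_*$, it says that the block error probability at noise level $\nu_*+u/\sqrt n$ tends to $\Phi(gu/\sigma)$. Here $\Phi$ is the standard normal distribution function, and $g,\sigma$ are explicit. The theorem assumes that the threshold channel is *simple*, which is the analogue of the single critical point in [3]. In Section 5 we prove that this is the generic case for all degrees, and the only case if $r=2\ell\ge8$ or $14\le r\le2\ell$. For other degrees, including $(3,6)$, we have not verified simplicity for the two named channels. We prove nothing about iterative decoding.

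We combine interpolation [17], the Aizenman–Sims–Starr scheme [2] and the pinning of random bits [18]. This was done at leading order in [5], and the use of unmatched sockets for regular graphs appears in [6, 17]. After pinning $\theta$ bits, the usual argument leaves an error $\theta^{-1/2}$ per step, which is too large here. A decomposition in the manner of Hoeffding [13] reduces it to $\theta^{-1}$. We can then run the scheme for characteristic functions. For central limit theorems in sparse spin systems by other methods, see [4].

**2. Preliminaries.** This section fixes the notation. The standard facts used in it can be found in [15] and in Chapter 4 of [21]. Logarithms are natural. Until Section 4, constants depend only on $\ell$ and $r$.

2.1. *Symmetric channels.* We identify a BMS channel with the law $x$ of its log-likelihood ratio $L\in(-\infty,\infty]$ under input $+1$. On input $X=\pm1$ its output is $XL$. Let $\mathcal X$ be the set of these laws, and let $\Delta_0,\Delta_\infty$ be the useless and the perfect channel. Put
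$$x_p=\mathbb E\tanh^{2p}(L/2),\qquad \gamma_p=\frac1{2p(2p-1)},\qquad d(x,x')=\sum_{p\ge1}\gamma_p|x_p-x'_p|.$$
Then $\mathbb E\tanh(L/2)=x_1$, and $(\mathcal X,d)$ is compact. The continuous operations $\circledast$ and $\boxtimes$ respectively add independent variables $L$ and multiply independent variables $\tanh(L/2)$. The entropy $H(x)=\mathbb E\log(1+e^{-L})$ satisfies
$$H(x)=\sum_p\gamma_p(1-x_p),\qquad H(x\circledast x')=\sum_p\gamma_p(1-x_p)(1-x'_p),\tag{2.1}$$
and $(x\boxtimes x')_p=x_px'_p$.

2.2. *The Bethe functional.* Let $w$ be the transmission channel. For $x\in\mathcal X$ we always write
$$y=x^{\boxtimes(r-1)},\qquad z=y^{\circledast\ell},\qquad \hat x=w\circledast y^{\circledast(\ell-1)},\qquad J(x)=H(x^{\boxtimes r}).$$
We call $x$ a *fixed point* if $\hat x=x$. The Bethe functional is
$$B_w(x)=H(w\circledast z)-a(x),\qquad a(x)=\ell H(y)-\ell(1-1/r)J(x).$$
Expanding $x_p^r=y_p^{r/(r-1)}$ around $y_p=1$ gives
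$$a(x)=\sum_{j\ge2}a_j\sum_p\gamma_p(1-y_p)^j,\qquad a_j>0.\tag{2.2}$$
Let $\mathcal K$ be the compact set of channels whose Bhattacharyya parameter $\mathfrak B(x)=\mathbb Ee^{-L/2}$ is at least $(r-1)^{-2}$. The following is standard; compare [15].

LEMMA 2.1. *Every maximizer of $B_w$ is a fixed point. Every fixed point other than $\Delta_\infty$ lies in $\mathcal K$.*

PROOF. By (2.1), the derivative of $B_w$ at $x$ towards $x'$ is
$$\ell(r-1)\sum_p\gamma_px_p^{r-2}(\hat x_p-x_p)(x'_p-x_p).$$
For $x\ne\Delta_0$ take $x'=\hat x$. If $x=\Delta_0\ne w$, the formula shows that $B_w$ increases strictly along the segment from $\Delta_0$ to $w$. The second claim follows from $\mathfrak B(\hat x)\le\mathfrak B(y)^2\le(r-1)^2\mathfrak B(x)^2$. □

Define
$$\Lambda_x(w)=\frac{H(w\circledast z)}{a(x)},\qquad \Lambda(w)=\max_{x\in\mathcal K}\Lambda_x(w).$$
The function $\Lambda$ is continuous and convex, and $\Lambda(\Delta_0)>1$. Since $B_w(\Delta_\infty)=0$, we have $\max B_w=0$ exactly when $\Lambda(w)\le1$. We call $w$ *critical* if $\Lambda(w)=1$. A critical channel is *simple* if $B_w$ has exactly one maximizer $x^*\neq\Delta_\infty$.

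2.3. *Codes and their subsystems.* Throughout, $r$ divides $\ell n$. Give each of $n$ nodes $\ell$ sockets, and order all sockets uniformly at random. Consecutive groups of $r$ sockets form the checks. Let $P_B(n,w)$ be the mean ML block error probability of this code. As $\ell\ge3$, its minimum distance is at least a constant times $n$ with probability tending to one [11, 21].

We use the equivalent coset formulation. The word $X$ is uniform on $\{\pm1\}^n$. The receiver sees the graph, the channel outputs $Y$, and the product of the bits in each check.

The *system* $(n,k,\theta)$ is obtained by omitting the last $k$ checks and revealing, or *pinning*, the bits at the last $\theta$ sockets. The remaining $s=rk-\theta$ sockets are *free*. Let $D$ denote the data of the system; it does not include the order of the free sockets. Put
$$F=F(n,k,\theta)=-\log\mathbb P(X\mid D)=A-T.$$
Here $A=-\sum_i\log\mathbb P(X_i\mid Y_i)$, and $e^{-T}$ is the probability of the revealed products and bits given the graph and $Y$. The variable $U=nH(w)-T$ depends only on $D$. Both $F$ and $U$ have mean $\mathcal H(n,k,\theta)=H(X\mid D)$.

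Adding a check or a pin decreases $F$, by at most $\log2$ on average. By exchangeability of the checks, $\mathcal H$ is convex in $k$. Every estimator $\hat X(D)$ satisfies
$$\mathbb P(\hat X=X,\ F>u)\le e^{-u}.\tag{2.3}$$

For a free socket $i$, let $L_i$ be the posterior log-odds of the *true* value of its bit. Let $\rho$ be the empirical law of these $L_i$, and put
$$\pi=\pi(n,k,\theta)=\mathbb E[\rho\mid D]\in\mathcal X.$$

**3. The conditional entropy.** An *extension* of a system chooses at most $m=\ell r(r+1)$ distinct free sockets uniformly at random, adds at most $r$ new nodes with outputs $Y'$, and reveals a vector $S$ of at most $m$ prescribed products of the bits involved. It increases $T$ by
$$\tau=-\log\mathbb P(S\mid D,\text{chosen sockets},Y').$$
Since $\mathbb P(\tau>u)\le2^me^{-u}$, all moments of $\tau$ are bounded. Let $\tau(x)$ be the corresponding variable when the chosen bits are independent and each is observed through the channel $x$. Its moments $\Gamma_j(x)=\mathbb E\tau(x)^j$ are continuous in $(x,w)$.

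For a pin, $\Gamma_1=H(x)$. For a check we write $\tau_c$ in place of $\tau(x)$. A *star* is a new node with $\ell$ checks, each joined to $r-1$ free sockets; for it we write $\tau_v$. The chain rule gives
$$\mathbb E\tau_c=J(x),\qquad B_w(x)=H(w)-\mathbb E\tau_v+\ell(1-1/r)\mathbb E\tau_c.\tag{3.1}$$

3.1. *A factorization estimate.* In this subsection, a fixed number of uniformly chosen sockets may also be removed from the free set and observed through a fixed BMS channel. Let $h_\theta=\mathbb EH(\pi)$, which decreases in $\theta$. For $s>m$ put
$$\varepsilon=h_\theta-h_{\theta+m}+\frac1{\theta+1}+\frac1s.$$
Suppose $\theta$ ranges over an integer interval $I$ on which $s\ge|I|\ge2$. By telescoping, the average of $\varepsilon$ is $O(\log|I|/|I|)$. It is $O(1/|I|)$ if $\min I\ge|I|/2$.

Define $\psi_L(u)=(1-e^{L-u})_+$ and
$$\eta(L)=\frac{\psi_L-\psi_{-L}}{1+e^L}\in L^2(\mathbb R),\qquad\eta(\infty)=0.$$
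The next proof uses a leave-one-out argument of the kind known from algorithmic stability [10].

LEMMA 3.1. *With the sum over the free sockets, $\mathbb E\|s^{-1}\sum_i\eta(L_i)\|^2\le C\varepsilon$.*

PROOF. Let $L$ be the log-odds of the true value of a bit given some data. Then $\eta(L)$ has conditional mean zero. Moreover $\mathbb E\|\eta(L)\|^2\le C$, because $\|\psi_L-\psi_{L'}\|^2\le|L-L'|$ and $\mathbb P(L<-u)\le e^{-u}$.

Let $L'$ correspond to finer data. Put $P=(1+e^{-L})^{-1}$, define $P'$ likewise, and let $v=\log(P'/P)$. We claim that
$$\|\eta(L')-\eta(L)\|^2\le C\min(|v|,v^2)+C\big(\sqrt{1-P'}-\sqrt{1-P}\big)^2.\tag{3.2}$$
On $L\ge0$ we have $\|d\eta/dL\|\le Ce^{-L/2}$, so the second term suffices there. On $L\le0$ the derivative is bounded, $\eta(L)$ is within bounded distance of $\psi_L-\psi_{-L}$, and $|L-L'|\le2|v|$. So the first term suffices there. For opposite signs, pass through $L=0$.

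As $\mathbb Ee^{-v}\le1$, we have
$$\mathbb E\min(|v|,v^2)\le C\,\mathbb E(e^{-v}-1+v)\le C\,\mathbb Ev.$$
Squared Hellinger distance is at most relative entropy. Hence the right side of (3.2) has mean at most $C\,\mathbb Ev$.

Now take two distinct random free sockets $i,j$. Put $\eta_i=\eta(L_i)$, and let $\eta_i^+$ be the same quantity after pinning $j$. Define $\eta_j,\eta_j^+$ symmetrically. Conditional centering gives $\mathbb E\langle\eta_i^+,\eta_j\rangle=\mathbb E\langle\eta_i,\eta_j^+\rangle=0$, so
$$\mathbb E\langle\eta_i,\eta_j\rangle=\mathbb E\langle\eta_i^+-\eta_i,\eta_j^+-\eta_j\rangle-\mathbb E\langle\eta_i^+,\eta_j^+\rangle.$$
By (3.2), the first term is at most $C(h_\theta-h_{\theta+1})$.

The pinned sockets together with $i,j$ form $\theta+2$ exchangeable sockets. Compute $\eta$ for each of them with the other $\theta+1$ pinned. The sum of these vectors has nonnegative squared norm, whence $\mathbb E\langle\eta_i^+,\eta_j^+\rangle\ge-C/(\theta+1)$. The diagonal terms contribute $C/s$. □

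LEMMA 3.2. *There is a function $\omega$ with $\omega(0+)=0$ such that every extension satisfies*
$$\mathbb E\big|\mathbb E[\tau\mid D]-\Gamma_1(\pi)\big|\le C\varepsilon,\qquad \mathbb E\big|\mathbb E[\tau^2\mid D]-\Gamma_2(\pi)\big|\le\omega(\varepsilon).$$

PROOF. Suppose $q\le m$ sockets are chosen. Let $\mu$ be the posterior law of their bits and $\bar\mu$ the product of its marginals. Then
$$\mathbb E\,\mathrm{KL}(\mu\|\bar\mu)=\sum_{j<q}(h_\theta-h_{\theta+j})\le m\varepsilon.\tag{3.3}$$
Pinsker's inequality and the uniform continuity of $u\log^2u$ on $[0,1]$ give the second assertion.

For the first, let $\bar\tau$ be computed from $\bar\mu$ in place of $\mu$, at the true $S$. By data processing, $\mathbb E[\bar\tau-\tau\mid D]$ is nonnegative and has mean at most $m\varepsilon$. Now $\bar\tau=g(L_{i_1},\dots,L_{i_q})$, where $g$ also depends on the independent channel noise of the new nodes. Explicitly,
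$$g=\sum_j\log(1+e^{-L_j})-\log\sum_E\prod_{j\in E}e^{-L_j}.$$
Here $j$ runs over the chosen and the new bits, and $E$ runs over the sets whose flipping preserves $S$. As $g$ lies between zero and the first sum, sampling with replacement changes its conditional mean by $O(1/s)$. It remains to compare $\mathbb E[\int g\,d\rho^{\otimes q}\mid D]$ with $\Gamma_1(\pi)$.

Put $\delta=\rho-\pi$ and separate the linear part of this $V$-statistic:
$$\begin{aligned}\rho^{\otimes q}-\pi^{\otimes q}={}&\sum_j\pi^{\otimes(j-1)}\otimes\delta\otimes\pi^{\otimes(q-j)}\\&+\sum_{i<j}\rho^{\otimes(i-1)}\otimes\delta\otimes\pi^{\otimes(j-i-1)}\otimes\delta\otimes\pi^{\otimes(q-j)}.\end{aligned}$$
The first sum has conditional mean zero. In a term of the second sum, fix the other arguments of $g$. Since $\delta$ has mass zero, we are left with $-\iint G\,d\delta\,d\delta$, where
$$G(L,L')=\log(c_0+c_1e^{-L}+c_2e^{-L'}+c_3e^{-L-L'}),\qquad c_0>0,\ c_i\ge0.$$

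Let $\Psi=s^{-1}\sum_i\eta(L_i)$. It vanishes far to the left and decays exponentially to the right, and $\Psi''+\Psi'=\delta$ as distributions. Integration by parts gives
$$\iint G\,d\delta\,d\delta=\iint\big[(\partial-1)(\partial'-1)\partial\partial'G\big]\Psi(L)\Psi(L')\,dL\,dL'.$$
We have $\partial G,\partial'G\in[-1,0]$, $|\partial\partial'G|\le1$ and
$$\partial\partial'G=(c_0c_3-c_1c_2)e^{-L-L'-2G}.$$
Thus the kernel in brackets is bounded by $C|\partial\partial'G|$. Since $\partial\partial'G$ has constant sign, the integral of its modulus in either variable is at most 1. Schur's test bounds the double integral by $C\|\Psi\|^2$, and Lemma 3.1 applies. □

3.2. *Moment formulae.* We first derive a lower bound by interpolation, and then compare two block lengths.

LEMMA 3.3. *Let $m\le\Theta\le k\le\ell n/(2r)$ and $x\in\mathcal X$. The average of $\mathcal H(n,k,\theta)+\theta H(\hat x)$ over $\Theta\le\theta<2\Theta$ is at least*
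$$nB_w(x)+k\big[rH(\hat x\boxtimes y)-(r-1)J(x)\big]-C(n/\Theta+k^2/n).$$

PROOF. Replace each of the $\ell n/r-k$ checks by observations of its $r$ sockets through $y$. The bits are then conditionally independent. A node with no free or pinned socket has entropy $H(\hat x\circledast y)$. One free socket changes this to $H(\hat x)$, and a pin changes it to zero. The total entropy is therefore
$$nH(\hat x\circledast y)+rk[H(\hat x)-H(\hat x\circledast y)]-\theta H(\hat x)+O(k^2/n).$$

Restore the checks one at a time. At each step, let $\pi$ refer to the system in which the $r$ sockets concerned are free. By Lemma 3.2, the check lowers its entropy by $\mathbb EJ(\pi)+O(\varepsilon)$. By (2.1), (3.3) and data processing, the $r$ observations lower it by at least $r\,\mathbb E\sum_p\gamma_py_p(1-\pi_p)-C\varepsilon$. Since
$$\pi_p^r-rx_p^{r-1}\pi_p+(r-1)x_p^r\ge0,$$
the increment of the entropy in this step is at least $(r-1)J(x)-rH(y)-C\varepsilon$. Sum, average over $\theta$, and use $H(\hat x)+H(y)-H(\hat x\circledast y)=H(\hat x\boxtimes y)$. □

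LEMMA 3.4. *Let $\theta\ge\ell r$. Let $D,\pi,\varepsilon,U^\circ$ refer to the base system $(n,k+\ell(r-1),\theta-\ell r)$, assumed to have more than $m$ free sockets. One can realize*
$$U(n,k,\theta)=U^\circ+\Delta^-,\qquad U(n+r,k,\theta)=U^\circ+\Delta^+$$
*so that $\mathbb E|\Delta^\pm|^3\le C$ and*
$$\mathbb E\big|\mathbb E[\Delta^+-\Delta^-\mid D]-rB_w(\pi)\big|\le C\Big(\varepsilon+\frac kn\mathbb Ed(\hat\pi,\pi)+\frac{k^2+n}{n^2}\Big),\tag{3.4}$$
$$\mathbb E\big|\mathbb E[(\Delta^+)^2-(\Delta^-)^2\mid D]-rV_w(\pi)\big|\le C\big(\omega(\varepsilon)+\varepsilon+k/n\big).\tag{3.5}$$
*Here $V_w(x)$ is continuous in $(x,w)$. If $B_w(x)=0$, it equals $\operatorname{Var}\tau_v-\ell(1-1/r)\operatorname{Var}\tau_c$.*

PROOF. The smaller system is the base extended by $\ell(r-1)$ checks and $\ell r$ pins, and $\Delta^-=-\tau$.

From the larger system delete $r$ fixed nodes, together with $\ell r$ checks and $\ell r$ pins that include all those touching these nodes. The surplus checks and pins are chosen at random. Given the pattern of the deleted part, the other sockets are placed uniformly. So the larger system is an extension of the base with an independent random pattern, and $\Delta^+=rH(w)-\tau$.

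With probability $1-O(k/n)$ the pattern consists of $r$ stars and $\ell r$ pins on old sockets. For this pattern, Lemma 3.2 and (3.1) give the main terms. The formula for $V_w$ holds because the components of $\tau(x)$ are independent and the two means agree when $B_w(x)=0$.

Outside an event of probability $O((k^2+n)/n^2)$, only two other patterns occur. In the first, one new socket stays free and its check is replaced by a check on old sockets. This changes $\Gamma_1(x)$ by $H(x\boxtimes y)-H(\hat x\boxtimes y)$. In the second, one of the pins is also moved to that new socket, a further change of $H(\hat x)-H(x)$. Both changes are at most $d(\hat x,x)$ in modulus. □

3.3. *Position and width of the window.* These estimates already locate the transition for every channel.

THEOREM 3.1. *For all $3\le\ell<r$, all $n$ and all $w\in\mathcal X$,*
$$|\mathcal H(n,0,0)-n\max B_w|\le C\sqrt n.\tag{3.6}$$
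*For any channels $w_n$, the probability $P_B(n,w_n)$ tends to 0 if $\sqrt n(\Lambda(w_n)-1)\to-\infty$, and to 1 if $\sqrt n(\Lambda(w_n)-1)\to\infty$.*

PROOF. Take $k=\Theta=\lceil\sqrt n\rceil$ and average over $\Theta\le\theta<2\Theta$. This changes the entropy by $O(\sqrt n)$, so Lemma 3.3 gives the lower bound in (3.6). Summing (3.4) from $n'=n/2+O(1)$ to $n$ gives
$$\mathcal H(n,0,0)-\mathcal H(n',0,0)\le(n-n')\max B_w+C\sqrt n.$$
Iteration gives the upper bound.

The variable $F(n,0,0)$ is a function of the socket order and the channel noise. Transposing two sockets, or resampling the noise at one node, changes it by $O(1)$ in $L^2$. To see this, compare both versions with the system in which the affected checks and node are deleted. The Efron–Stein inequality and the spectral gap of random transpositions [8] give $\operatorname{Var}F\le Cn$. If $\sqrt n(\Lambda(w_n)-1)\to\infty$, then $\mathbb EF/\sqrt n\to\infty$ by (3.6). Hence $P_B\to1$ by (2.3).

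In the other case, erase each output with probability $\lambda=(1-\Lambda(w_n))/\Lambda(\Delta_0)$. The resulting channel has $\Lambda\le1$, so the entropy is at most $C\sqrt n$. Reveal the erased outputs one by one. By (2.1), revealing $Y_i$ gives information at least $\frac12w_{n,1}\mathbb E\operatorname{Var}(X_i\mid D)$, where $D$ is the unerased data. Moreover $B_{w_n}(\Delta_0)\le0$ implies $w_{n,1}\ge1-\ell/r$. Thus the mean bit error rate is $O(1/(\lambda\sqrt n))=o(1)$. By the minimum distance bound, the coset word nearest to the bitwise estimate equals $X$ with probability tending to one. □

**4. The Gaussian scaling law.** Let $w$ be a simple critical channel with maximizer $x^*$. Take independent variables $L_0,u_1,\dots,u_\ell,t_1,\dots,t_r$. Here $L_0$ has law $w$, while $t_i$ and $u_j$ are distributed as $\tanh(L/2)$ under $x^*$ and $(x^*)^{\boxtimes(r-1)}$, respectively. Define
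$$\zeta=\log\Big(\prod_j(1+u_j)+e^{-L_0}\prod_j(1-u_j)\Big),$$
$$\sigma^2=\operatorname{Var}\zeta-\ell(1-1/r)\operatorname{Var}\log(1+t_1\cdots t_r).$$

THEOREM 4.1. *Let $3\le\ell<r$ and let $w$ be a simple critical channel. Let the channels $w_N$ satisfy*
$$|w_{N,p}-w_p|\le C_0\sqrt{p/N}\qquad\text{for all }p\ge1.\tag{4.1}$$
*Then $\sigma^2>0$ and*
$$P_B(N,w_N)=\Phi\Big(\frac{\sqrt N\,B_{w_N}(x^*)}{\sigma}\Big)+o(1).$$
*If $\sqrt NB_{w_N}(x^*)\to\xi$, then $F(N,0,0)/\sqrt N$ converges in distribution to the positive part of $Z\sim\mathcal N(\xi,\sigma^2)$.*

The proof occupies this section. Systems of every length $n$ now use the channel $w_N$, and constants may also depend on $w$ and $C_0$. By (2.1) and (4.1), the functions
$$e_N=\sqrt N(B_{w_N}-B_w)$$
are bounded and equicontinuous. Put $\beta_N=B_{w_N}(x^*)$, $J_*=J(x^*)$ and $H_*=H(x^*)$. Passing to subsequences, we assume $\sqrt N\beta_N\to\xi$.

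Let the integer $K=K(N)\le\log N$ tend to infinity sufficiently slowly. The required rate does not depend on the particular sequence satisfying (4.1). Set
$$\Theta_0=\lceil N^{1/4}\rceil,\qquad\Theta=\lceil K\sqrt N\rceil,\qquad k_1=K^2\Theta.$$
Let $\theta_0$ and $\theta_1$ be uniform on $[0,\Theta_0)$ and $[\Theta,2\Theta)$, independently of everything else. Let $\mathcal L$ be the set of $n\in[N/K,2N]$ with $n\equiv N\pmod r$, and put
$$Z_n=F(n,k_1,\theta_1)-k_1J_*+\theta_1H_*.$$
Since $x^*$ is a fixed point for $w$, Lemma 3.3 gives, uniformly on $\mathcal L$,
$$\mathbb EZ_n\ge n\beta_N-o(\sqrt N).\tag{4.2}$$

4.1. *The two phases.* We first show that $\pi$ is usually close to $x^*$ or to $\Delta_\infty$. Let $\varrho(x)=\min\{d(x,x^*),H(x)\}$.

LEMMA 4.1. *Let $\Theta_0\le k\le2k_1$, and let $I\subset[0,k]$ be an interval of at least $\Theta_0$ integers. The average of $\mathbb E[\varrho(\pi)+d(\hat\pi,\pi)]$ over $n\in\mathcal L$ and $\theta\in I$ is at most $K^{-10}$. If also $k\ge k_1$, then for every $n\in\mathcal L$ and $\theta\le2\Theta$,*
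$$\mathbb Ed(\pi,x^*)\le C\big(K^{-2}+\mathbb E\varrho(\pi)+\varepsilon\big).\tag{4.3}$$

PROOF. Sum (3.4) over $n\in\mathcal L$, with base $(n,k,\theta)$. The entropies telescope. The last is nonnegative, and the first is $O(k_1)$ by (3.6). As $B_w\le0$, the average of $\mathbb E|B_w(\pi)|$ tends to zero at a rate independent of $K$. The zeros of $B_w$ are $x^*$ and $\Delta_\infty$, and both are fixed points for $w$. Compactness and the slow growth of $K$ give the first claim.

For the second, Lemma 3.3 gives $\mathcal H(n,k,\theta)\ge kJ_*-C\Theta$, while $\mathcal H(n,\Theta,\theta)\le C\Theta$. Convexity in $k$ and Lemma 3.2 yield $\mathbb EJ(\pi)\ge J_*-C(K^{-2}+\varepsilon)$. Finally,
$$d(x,x^*)\le C(J_*-J(x))+C'\varrho(x)$$
for suitable $C,C'$, because $J$ is Lipschitz and $J(\Delta_\infty)=0<J_*$. □

In what follows $\kappa>0$ is fixed and $k_\kappa=\lceil\kappa\sqrt N\rceil$.

LEMMA 4.2. *Let $n/N\to1$, $\theta<\Theta_0$ and $\delta\to0$. Let $E$ be the event that $H(\pi(n,j,\theta))\le\delta$ for some $k_\kappa\le j\le k_1$. Then $F(n,k_\kappa,0)\mathbb 1_E/\sqrt N\to0$ in probability. If $\theta=0$, some decoder for the full code satisfies $\mathbb P(E\cap\{\text{error}\})\to0$.*

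PROOF. The last unpinned socket is uniform among the free sockets at every stage. Hence $H(\pi(n,j,\theta))$ is a supermartingale as $j$ decreases. Optional stopping gives
$$\mathbb E[H(\pi(n,j,\theta));E]\le\delta,\qquad\Theta_0\le j\le k_\kappa.\tag{4.4}$$

Let $D^+$ be the data of the full code, with unordered checks, together with the $\theta$ pins. Consider the optimal bitwise estimate based on $D^+$. By (4.4), its error fraction among the free sockets of $(n,k_\kappa,\theta)$ has expectation $O(\delta)$ on $E$. Given $X$ and $D^+$, the checks without pins are in uniformly random order. The omitted ones are thus a uniform sample of growing size, so the overall error fraction differs from the sampled one by $o_P(1)$. By the minimum distance bound, $X$ can be recovered from $D^+$ on $E$, up to probability $o(1)$.

By (2.3), $-\log\mathbb P(X\mid D^+)$ is bounded in probability on $E$. Adding a check decreases $F$ by at most $rH(\pi)$ in conditional mean. So by (4.4), $F(n,k_\kappa,0)$ exceeds $-\log\mathbb P(X\mid D^+)$ by a nonnegative amount whose mean on $E$ is $O(k_\kappa\delta+\Theta_0)$. □

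Call $n\in\mathcal L$ *good* if $\mathbb E\varrho(\pi(n,k,\theta))$ has average at most $K^{-9}$ on each of the sets
$$\{k_1\}\times[0,2\Theta)\qquad\text{and}\qquad[\Theta_0,k_1]\times[0,\Theta_0).$$
By Lemma 4.1, all but $O(N/K)$ lengths are good.

LEMMA 4.3. *For good $n$ we have $\mathbb E(Z_n)_+\le\mathcal H(n,0,0)+o(\sqrt N)$. If also $n/N\to1$, then*
$$F(n,k_\kappa,0)=(Z_n+k_\kappa J_*)_++o_P(\sqrt N).$$

PROOF. Suppose $O(k_1)$ pins or checks are added successively. By orthogonality of martingale differences, the sum of the increments $\tau$ differs from the sum of their conditional means by $O(\sqrt{k_1})$ in $L^2$.

For a pin the conditional mean is $H(\pi)$. Thus (4.3) gives $F(n,k_1,\theta_0)=Z_n+k_1J_*+o(\sqrt N)$ in $L^1$. For checks we use Lemma 3.2 and obtain, in $L^1$ and for $\Theta_0\le k\le k_1$,
$$F(n,k,\theta_0)=Z_n+kJ_*+\sum_{k<j\le k_1}\big[J_*-J(\pi(n,j,\theta_0))\big]+o(\sqrt N).$$
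Each summand is at least $-r\varrho(\pi)$. Hence $F(n,k,0)\ge(Z_n+kJ_*)_+$ up to an error $o(\sqrt N)$ in $L^1$. Taking $k=\Theta_0$ proves the first claim.

Now take $k=k_\kappa$, and let $E$ be the event of Lemma 4.2 with $\theta=\theta_0$ and $\delta=K^{-4}$. On $E$, that lemma supplies the matching upper bound. Outside $E$, each summand is at most $CK^4\varrho(\pi)$ in modulus. The sum of these bounds has mean $O(k_1K^{-5})=o(\sqrt N)$. □

4.2. *Change of measure.* Lemma 3.4 concerns $U$, whereas decoding concerns $F=U+A-\mathbb EA$. We recover the joint law by reversing the argument of Le Cam's third lemma.

Let $n/N\to1$ and put
$$\tilde A=\frac{A-\mathbb EA}{\sqrt N},\qquad A_0=\log(1+e^{-L_0}),\qquad v=\operatorname{Var}A_0.$$
Then $\tilde A\to\mathcal N(0,v)$. For $0\le\alpha\le1$, let $\mathbb P^\alpha$ have density proportional to $e^{-\alpha\tilde A}$. This is our model for another BMS channel $w_N^\alpha$, obtained by reweighting $L$ and multiplying it by $1+\alpha/\sqrt N$. This channel satisfies (4.1) with a larger constant, since $|L\,\partial_L\tanh^{2p}(L/2)|\le C\sqrt p$. We take $K$ to suit that constant, and mark quantities computed for $w_N^\alpha$ by a superscript $\alpha$. Three facts will be used.

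(a) The densities are bounded in $L^2$. So if $(R_N,\tilde A)\to(R,G)$ in distribution under $\mathbb P$, then
$$\mathbb E^\alpha e^{itR_N}\to e^{-\alpha^2v/2}\,\mathbb Ee^{itR-\alpha G}.$$
Conversely, suppose $R_N$ converges in distribution under every $\mathbb P^\alpha$. Then $(R_N,\tilde A)$ is tight, and this formula determines its limit.

(b) Under $\mathbb P^\alpha$, the difference $T^\alpha-T$ is bounded in probability. Indeed, $e^{T-T^\alpha}$ is the quotient of the likelihood ratios of $D$ and of $Y$. Each of these ratios has bounded $\mathbb P^\alpha$-mean, and is below $u$ with $\mathbb P^\alpha$-probability at most $u$.

(c) Let $c=\operatorname{Cov}(\tau_v,A_0)$, computed for $(x^*,w)$. At $x^*$, replacing $w_N$ by $w_N^\alpha$ changes $\mathbb E\tau_v$ by $-(\alpha c+o(1))/\sqrt N$, and it changes $H(w_N)$ by $-(\alpha v+o(1))/\sqrt N$. Reweighting produces these terms. Using the new likelihoods instead of the old ones costs at most the relative entropy of a single tilted node, which is $O(1/N)$.

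LEMMA 4.4. *If $n\in\mathcal L$ and $n/N\to1$, then $(Z_n/\sqrt N,\tilde A)$ converges to a Gaussian pair $(Z,G)$ with $Z\sim\mathcal N(\xi,\sigma^2)$ and $\operatorname{Cov}(Z,G)=v-c>0$.*

PROOF. Put
$$M_j=U(j,k_1,\theta_1)-k_1J_*+\theta_1H_*-j\beta_N,$$
and choose a good $n_0=O(N/K)$. Lemma 4.3, (3.6) and (4.2) give $\mathbb E|Z_{n_0}|=o(\sqrt N)$. Hence $\mathbb E|M_{n_0}|=o(\sqrt N)$.

Apply Lemma 3.4 to the steps $j\to j+r$ from $n_0$ to $n$. Up to the error in (3.4), the conditional drift of $M_j$ is
$$rB_w(\pi)+rN^{-1/2}\big(e_N(\pi)-e_N(x^*)\big).$$
By Lemma 4.1, the errors sum to $O(N/\Theta+K^{-6}\sqrt N+K^8)=o(\sqrt N)$. By (4.3), the average of $\mathbb Ed(\pi,x^*)$ tends to zero, so the terms containing $e_N$ also sum to $o(\sqrt N)$ in $L^1$. Since $B_w\le0$, and $\mathbb EM_n\ge-o(\sqrt N)$ by (4.2), it follows that
$$\sum_j\mathbb E|B_w(\pi)|=o(\sqrt N).$$
Thus the sum of the absolute drifts is $o(\sqrt N)$ in mean.

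Let $\chi_j=\mathbb Ee^{itM_j/\sqrt N}$ and $\sigma_0^2=V_w(x^*)$. Expand $\chi_j$ and $\chi_{j+r}$ to second order around the common base. By the drift estimate and (3.5),
$$\chi_{j+r}=\Big(1-\frac{rt^2\sigma_0^2}{2N}\Big)\chi_j+\delta_j,\qquad\sum_j|\delta_j|\to0.$$
As $\chi_{n_0}\to1$, we get $M_n/\sqrt N\to\mathcal N(0,\sigma_0^2)$.

The same holds for $M_n^\alpha$ under $\mathbb P^\alpha$. By (3.1), (b) and (c), we have $M_n^\alpha=M_n-\alpha c\sqrt N+o_P(\sqrt N)$. So $M_n/\sqrt N\to\mathcal N(\alpha c,\sigma_0^2)$ under $\mathbb P^\alpha$. By (a), the pair $(M_n/\sqrt N,\tilde A)$ has a centered Gaussian limit with covariance $-c$.

Now $Z_n=M_n+\sqrt N\tilde A+n\beta_N$. Also $\zeta=A_0-\tau_v+\ell\log2$ and $\tau_c=\log2-\log(1+t_1\cdots t_r)$. The limiting variance is therefore $\sigma_0^2-2c+v=\sigma^2$. Finally, $v-c=\operatorname{Cov}(\zeta,A_0)>0$, because $L_0$ is not constant and both $A_0$ and $\mathbb E[\zeta\mid L_0]$ decrease strictly in $L_0$. □

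4.3. *The block error probability.* It remains to pass from good lengths to $N$ itself, and then to decode.

LEMMA 4.5. *For every $\kappa>0$, $F(N,k_\kappa,0)/\sqrt N$ converges in distribution to $(Z+\kappa J_*)_+$.*

PROOF. Choose good lengths $n^-\le N\le n^+$ with $n^+-n^-=O(N/K)$, and write $\tilde U_n=U(n,k_\kappa,0)/\sqrt N$. By Lemmas 4.3 and 4.4,
$$(\tilde U_n,\tilde A)\to\big((Z+\kappa J_*)_+-G,\ G\big)\qquad\text{for }n=n^\pm.$$
By (b) and (c), $\tilde U_n^\alpha=\tilde U_n-\alpha v+o_P(1)$ under $\mathbb P^\alpha$ whenever $n/N\to1$. By (a), the variables $\tilde U^\alpha_{n^-}$ and $\tilde U^\alpha_{n^+}$ thus have the same limit under $\mathbb P^\alpha$.

Add a number of pins that is uniform on $[\Theta',2\Theta')$, where $\Theta'=\lceil\sqrt{N/K}\rceil$. This changes $\tilde U_n^\alpha$ by $o(1)$ in $L^1$. Let $f$ be bounded and increasing, with two bounded derivatives. Since $B_{w_N^\alpha}\le C/\sqrt N$, Lemma 3.4 shows that each step between $n^-$ and $n^+$ increases $\mathbb E^\alpha f(\tilde U_n^\alpha)$ by at most $O(1/(\Theta'\sqrt N))$. These bounds sum to $O(K^{-1/2})$.

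The value at $N$ is therefore squeezed between the values at $n^-$ and $n^+$, up to $o(1)$. So $\tilde U_N$ has the same limit as $\tilde U_{n^\pm}$ under every $\mathbb P^\alpha$. The converse part of (a) completes the proof. □

PROOF OF THEOREM 4.1. Lemma 4.4 shows that $\sigma>0$. Letting $\kappa\downarrow0$ in Lemma 4.5 gives $F(N,0,0)/\sqrt N\to Z_+$. With (2.3), this yields $\liminf P_B\ge\Phi(\xi/\sigma)$.

For the upper bound, fix $\kappa>0$ and consider a system $(N,j,0)$ with $k_{\kappa/2}\le j\le k_\kappa$. Let $X'$ be a conditionally independent sample from the posterior, and let $Q$ be the average of $X_iX'_i$ over the free sockets. Then $\pi_1=\mathbb E[Q\mid D]$. The first term of the series for $H$ shows that the next check satisfies
$$\mathbb E[\tau\mid D]\ge\tfrac12\mathbb E[1-Q^r\mid D]-C/s.$$

Over the free sockets, both $X_i\tanh(Y_i/2)$ and $X'_i\tanh(Y_i/2)$ have average $w_1+o_P(1)$, where $w_1=\mathbb E\tanh(L_0/2)>0$. Since $1+X_iX'_i=|X_i+X'_i|$, we get $Q\ge-1+w_1$ with probability tending to one. In that range $1-Q\le C(1-Q^r)$. Hence
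$$1-\pi_1\le C\,\mathbb E[\tau\mid D]+o(1),\tag{4.5}$$
where the last term tends to zero in $L^1$, uniformly in $j$.

The conditional means in (4.5) sum over $j$ to at most $F(N,k_\kappa,0)+o_P(\sqrt N)$. By Lemma 4.5, this is $o(\sqrt N)$ on an event of probability at least $\mathbb P(Z+\kappa J_*<0)-o(1)$. On that event, up to probability $o(1)$, some $j$ has $1-\pi_1=o(1)$, and therefore $H(\pi)=o(1)$. Lemma 4.2, applied with $\kappa/2$, gives
$$\limsup P_B\le\mathbb P(Z+\kappa J_*\ge0).$$
Let $\kappa\downarrow0$. □

For the binary symmetric and Gaussian families $w(\nu)$, the moments $w_p(\nu)$ have derivatives that are locally bounded uniformly in $p$. They are nonpositive, and $w_1'<0$. So there is a unique $\nu_*$ with $\Lambda(w(\nu_*))=1$, and (4.1) holds for $w_N=w(\nu_*+u/\sqrt N)$.

COROLLARY 4.2. *For either family, if $w(\nu_*)$ is simple, then for every real $u$,*
$$P_B\big(n,w(\nu_*+u/\sqrt n)\big)\to\Phi(gu/\sigma),\qquad g=\frac{d}{d\nu}B_{w(\nu)}(x^*)\Big|_{\nu=\nu_*}>0.$$

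**5. Simple critical channels.** We now verify the hypothesis of Theorem 4.1. At a fixed point $w\circledast z=x\circledast y$, so (2.1) gives
$$B_w(x)=\sum_p\gamma_pb(x_p)=\frac1\ell\sum_{j\ge2}(j-\ell)a_j\sum_p\gamma_p(1-y_p)^j,\tag{5.1}$$
with $a_j$ as in (2.2) and
$$b(q)=1-\frac\ell r-q+(\ell-1)q^{r-1}-\Big(\ell-1-\frac\ell r\Big)q^r.$$

5.1. *Arbitrary degrees.* The first result rests on the convexity of $\Lambda$.

THEOREM 5.1. *For all $3\le\ell<r$, the simple channels form a dense $G_\delta$ subset of the compact set of critical channels.*

PROOF. The diameter of the set of maximizers of $x\mapsto\Lambda_x(w)$ on $\mathcal K$ is upper semicontinuous in $w$. This gives the $G_\delta$ property.

Given a critical $w$, mix it with a little $\Delta_0$ to get $w'$ with $\Lambda(w')>1$. Let $(c_j)$ be dense in $\mathcal X$, and put $w''=w'+\sum_j\lambda_j(c_j-w')$. Here the $\lambda_j$ are independent and uniform on $[0,\delta2^{-j}]$, with $\delta$ so small that $\Lambda(w'')>1$. By convexity, $\Lambda(w'')$ is almost surely differentiable in each $\lambda_j$. All maximizing $x$ then share the values $\Lambda_x(c_j)-\Lambda_x(w')$ and $\Lambda_x(w'')$, and hence the whole functional $\Lambda_x$.

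Mixing $w''$ with $\Delta_\infty$ multiplies all $\Lambda_x(w'')$ by a common factor. In this way we obtain a critical channel near $w$ whose nontrivial maximizers all have the same $\Lambda_x$.

Let $x,x'$ be two of them. Testing on binary symmetric channels in (2.1) shows that $1-z'_p=\mu^\ell(1-z_p)$ for all $p$, where we may assume $0<\mu\le1$. Thus $z'=\mu^\ell z+(1-\mu^\ell)\Delta_\infty$. The transform $\mathbb Ee^{-tL}$, $0<t<1$, is nonnegative, is multiplicative under $\circledast$, and determines the law. Hence $1-y'_p=\mu(1-y_p)$.

The last expression in (5.1) vanishes for both $y$ and $y'$. But $(j-\ell)\mu^{j-\ell}$ increases strictly in $\mu$ for every $j\ne\ell$. So $\mu=1$ and $x=x'$. □

5.2. *Arbitrary channels.* For the following degrees no exceptional channel exists.

THEOREM 5.2. *If $r=2\ell\ge8$, or if $14\le r\le2\ell$ and $\ell<r$, then every critical channel is simple. In particular, the conclusion of Corollary 4.2 holds unconditionally for these degrees.*

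PROOF. Write $u=1-q$. Then
$$b'(q)=-1+q^{r-2}\big(1+(\ell r-\ell-r)u\big),$$
which increases on $[0,0.73]$. At $q=0.73$ it is negative for $(\ell,r)=(4,8),(5,10),(6,12),(13,14)$. Its value there increases in $\ell$, and decreases in $r$ along $\ell=r-1\ge13$. So $b$ decreases strictly on $[0,0.73]$ in all our cases.

We claim that a fixed point $x\ne\Delta_\infty$ with $x_1>0.73$ has $B_w(x)<0$. This suffices. Indeed, let $x^0$ be the fixed point reached by iterating $x\mapsto\hat x$ from $\Delta_0$. Monotonicity under degradation gives $x_p^0\le x_p$ for every fixed point $x$. By the claim and (5.1), a nontrivial maximizer $x\ne x^0$ would satisfy $B_w(x^0)>B_w(x)$, which is impossible.

To prove the claim, note that $b$ decreases in $\ell$. For $\ell=r/2$ it equals $u-\frac12+\frac12q^{r-1}(1+(r-3)u)$, which decreases in $r$. Hence
$$b(q)\le b_8(q):=\tfrac12-q+3q^7-\tfrac52q^8.$$
We have $b_8''=14q^5(9-10q)$ and $b_8(1)=b_8'(1)=0$. Direct evaluation gives
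$$b_8(0.52)<0,\qquad b_8(0.73)<-0.10019,\qquad b_8(0.9)<-0.0412.$$
By convexity, $b_8(q)\le\frac12(1-q/0.52)_+$ on $[0,0.73]$, and $b_8\le-0.371u$ on $[0.73,0.9]$. Since $b_8''$ decreases on $[0.9,1]$, we have $b_8\le-4.12u^2$ there. With $\bar t=-\log0.73$, these bounds give
$$b(e^{-t})\le-t^2f(t),\qquad f(t)=0.318\min(10,1/t),\qquad0<t\le\bar t.$$

If all $x_p$ exceed $0.73$, the claim follows at once. Otherwise let $P$ be the last index with $x_P>0.73$, and write $x_P=e^{-P\lambda}$. Since $x_p^{1/p}$ increases, $x_p\le e^{-p\lambda}$ for $p\le P$ and $x_p\ge e^{-p\lambda}$ for $p>P$. In particular, $0<\lambda<\bar t\le(P+1)\lambda$. As $t^2f(t)$ increases,
$$B_w(x)\le-\sum_{p\le P}\gamma_p(p\lambda)^2f(p\lambda)+\frac12\sum_p\gamma_p\big(1-e^{-p\lambda}/0.52\big)_+.\tag{5.2}$$

If $\lambda\ge0.1$, the term $p=1$ of the first sum is $0.159\lambda$. If $\lambda<0.1$, use $\gamma_1=1/2$, $\gamma_p\ge1/(4p^2)$ and the monotonicity of $f$. They bound that sum below by $\frac\lambda4\int_0^{\bar t}f>0.17\lambda$.

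For the second sum, telescoping gives $\sum_{p\ge t}\gamma_p\le1/(4t-3)$ for $t\ge1$. Put $t_0=-\log0.52$, so that $t_0-3\bar t/4>0.417$. The last term of (5.2) is at most
$$\frac12\int_0^\infty\frac{\lambda e^{-t}\,dt}{4(t_0+t)-3\lambda}\le\frac\lambda8\int_0^\infty\frac{e^{-t}\,dt}{t+0.417}\le\frac\lambda8\log\Big(1+\frac1{0.417}\Big)<0.153\lambda,$$
where the second inequality is formula 5.1.20 of [1]. Thus $B_w(x)<0$. □
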